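\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{quest}[thm]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\hm}{\mathcal{H}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\apmd}{\operatorname{ap}\operatorname{md}}

\begin{document}

\title[Harmonic maps in higher dimensions]{Regularity of harmonic maps from higher-dimensional domains to spaces with quadratic isoperimetric inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

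\begin{abstract}
We determine what remains of the Schoen--Uhlenbeck theory when the target is only assumed to satisfy a local quadratic isoperimetric inequality for curves. Every energy minimizing map from an $n$-dimensional Euclidean domain to such a space is H\"older continuous in the mean at all points outside a set of dimension at most $n-3$, and its increments satisfy an integral estimate with the sharp exponent $3$. Partial regularity in the usual sense, however, fails completely. We construct a minimizer of the Dirichlet energy from the $3$-ball to a compact Lipschitz submanifold of Euclidean space which is continuous at no point.
\end{abstract}

\maketitle

\section{Introduction and statement of main results}

\subsection{Background}
Two classical theorems describe energy minimizing maps with values in a compact smooth manifold. By Morrey \cite{Mor48}, they are smooth if the domain is two-dimensional. By Schoen--Uhlenbeck \cite{SU82}, on a domain of dimension $n\geq3$ they are smooth outside a closed set of dimension at most $n-3$. This set is rectifiable, as shown by Simon \cite{Sim95} for analytic targets and by Naber--Valtorta \cite{NV17} in general. The latter paper also proves the optimal integrability statement that the gradient lies in weak $L^3$.

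For singular targets of non-positive curvature, minimizers are locally Lipschitz in all dimensions \cite{GS92}, \cite{KS93}. Lytchak and Wenger \cite{LW16} discovered that in dimension two curvature can be dispensed with. A local quadratic isoperimetric inequality in a proper target already forces H\"older continuity. Their theorem underlies, for example, the regularity of the harmonic spheres in \cite{MVW25}. In higher dimensions there are partial regularity theorems for rough domains and smooth targets, see \cite{Shi96}, \cite{GJZ19}. We are not aware of a counterpart of the Schoen--Uhlenbeck theorem in the generality of \cite{LW16}, or even for Lipschitz manifolds. The classical proof starts from the principle that small energy implies continuity, and this principle is derived from the fact that the target looks Euclidean at small scales.

In this paper we show that the principle is false for Lipschitz manifolds, and that the codimension three estimates nevertheless hold for every complete target with a local quadratic isoperimetric inequality.

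\subsection{Main regularity results}
Throughout, $\Omega\subset\R^n$ is a bounded Lipschitz domain, $n\geq3$, and $(X,d)$ is a complete metric space. The letter $E$ stands for either the Korevaar--Schoen energy or the Reshetnyak energy on $W^{1,2}(\Omega,X)$, see Section~\ref{sec:prelim}. If $X$ is a closed subset of Euclidean space then the first of these is the Dirichlet integral. A map is called \emph{harmonic} if it minimizes $E$ among all maps with the same trace. We write $\bar u$ for a representative of $u$ which equals the approximate limit of $u$ wherever this limit exists. The class of targets is that of \cite{LW16}, without the assumption of properness.

\begin{defn}
We say that $X$ has a local quadratic isoperimetric inequality, with constants $C_X,l_0>0$, if each Lipschitz loop in $X$ of length $l\leq l_0$ is the trace of a $W^{1,2}$-map of the unit disc $D$ whose area is at most $C_Xl^2$.
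\end{defn}

Examples are compact Lipschitz manifolds, Banach spaces, complete ${\rm CAT}(\kappa)$-spaces and the sub-Riemannian Heisenberg groups of dimension at least five, see \cite{LW17}. Our first result is the following.

\begin{thm}\label{thm:main}
Suppose $X$ has a local quadratic isoperimetric inequality and $u\in W^{1,2}(\Omega,X)$ is harmonic. For every compact set $K\subset\Omega$ there exist $p,C<\infty$ with the following properties.
\begin{enumerate}
\item[(i)] For all sufficiently small $h\in\R^n$,
$$\int_K d\big(u(x+h),u(x)\big)^p\,dx\leq C\,|h|^3 .$$
\item[(ii)] Let $\alpha\in(0,1)$ and $s>n-3+p\alpha$. For every $\eps>0$ there is an open set $G$ of Hausdorff content $\hm^s_\infty(G)<\eps$ such that $\bar u|_{K\setminus G}$ is $\alpha$-H\"older continuous.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:dim}
For $X$ and $u$ as above there is a set $S\subset\Omega$ of Hausdorff dimension at most $n-3$ such that every $x\in\Omega\setminus S$ satisfies, for some $\alpha=\alpha(x)>0$,
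$$\fint_{B(x,r)}d\big(u(y),\bar u(x)\big)\,dy=O(r^\alpha)\qquad\text{as }r\to0.$$
\end{cor}

A general map in $W^{1,2}$ can fail to be approximately continuous on a set of dimension $n-2$. The exponent $3$ in (i) and the bound $n-3$ cannot be improved, because $x/|x|$ minimizes the Dirichlet energy among maps from the $3$-ball to $S^2$, see \cite{Lin87}. Statement (i) is our substitute for the weak $L^3$ bound of \cite{NV17}. That bound itself is false here, since harmonic discs in narrow cones have arbitrarily small H\"older exponents \cite{LW17}. The rectifiability theorem survives in the following form.

\begin{thm}\label{thm:rect}
For $X$ and $u$ as above, the set
$$\Sigma=\Big\{x\in\Omega:\ \limsup_{r\to0}\ r^{2-n}E(u|_{B(x,r)})>0\Big\}$$
is countably $(n-3)$-rectifiable. If $n=3$ then it is countable.
\end{thm}

None of these statements produces a point at which $u$ is continuous. Our second main result shows that there need not be one.

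\begin{thm}\label{thm:example}
Let $B$ be the unit ball of $\R^3$. There exist a Lipschitz map $Z\colon\R^m\to\R^{m'}$, with graph $X\subset\R^{m+m'}$, and a map $u\in W^{1,2}(B,X)$ with Lipschitz trace such that:
\begin{enumerate}
\item[(i)] $u$ minimizes the Dirichlet energy among all maps to $X$ with the same trace;
\item[(ii)] the essential oscillation of $u$ on every ball in $B$ is bounded below by one positive constant, so that no representative of $u$ is continuous at any point.
\end{enumerate}
Moreover, $u$ takes its values in a closed $9$-dimensional Lipschitz submanifold of $X$, and hence is also harmonic as a map to this compact manifold.
\end{thm}

Adding dummy variables gives nowhere continuous minimizers in every dimension $n\geq3$. Thus the continuity theorem of \cite{LW16} has no analog beyond dimension two, even after a closed null set is removed. Nowhere continuous examples were known for weakly harmonic maps to spheres \cite{Riv95}, which are not minimizing, and for linear elliptic systems with coefficients that are measurable functions on the domain \cite{JMS89}. In Theorem~\ref{thm:example} the domain is flat, the functional is the standard one and the map is an absolute minimizer.

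\subsection{A density estimate for stationary fields}
Our regularity results come from an estimate in which the target no longer appears. A \emph{stationary field} on an open set $U\subset\R^n$ is a locally integrable field $A$ of positive semi-definite symmetric matrices whose trace $e=\tr A$ satisfies
\begin{equation}\label{eq:stat}
\int_U\big(e\dv\xi-2\langle A,\nabla\xi\rangle\big)=0\qquad\text{for all }\xi\in C_c^\infty(U,\R^n).
\end{equation}
The model is the pull-back metric of a smooth harmonic map. We define
$$\theta(x,r)=r^{-n}\int_{B(x,r)}\big(r^2-|y-x|^2\big)\,e(y)\,dy .$$
For a cube $Q$ with side length $\ell(Q)$ we put $\Lambda(Q)=\sup_{x\in Q}\theta(x,\ell(Q))$.

\begin{thm}\label{thm:field}
Let $A$ be a stationary field on $U\subset\R^n$, $n\geq3$. Suppose there are $\gamma>1$ and $C_0$ such that
\begin{equation}\label{eq:RH}
\Big(\fint_{B(x,r/2)}e^\gamma\Big)^{1/\gamma}\leq C_0\fint_{B(x,r)}e
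\end{equation}
whenever $\bar B(x,r)\subset U$. Then there are $q$ and $C$, depending only on $n,\gamma,C_0$, such that
$$\int_Q\theta(x,r)^q\,dx\leq C\,\Lambda(Q)^q\,\ell(Q)^{n-3}\,r^3$$
for every cube $Q\subset U$ with $\dist(Q,\partial U)>2\ell(Q)$ and every $0<r\leq\ell(Q)$.
\end{thm}

For smooth targets the density is bounded from below at singular points, and only the points above this threshold have to be counted. Here there is no threshold. Singularities of all strengths may occur, and Theorem~\ref{thm:field} counts them simultaneously, with polynomial dependence on the strength. This dependence is what yields H\"older estimates.

\subsection{Outline of proof and questions}
The isoperimetric inequality enters only through the energy filling inequality of \cite{LW16}. We use it on the two-dimensional cells of the grid construction of Luckhaus \cite{Luc88} and obtain \eqref{eq:RH} for the energy density. For smooth targets, higher integrability of this kind goes back to \cite{HKL88}. The energy need not be differentiable under variations of the domain, but the Hahn--Banach theorem still provides a stationary field whose trace is the energy density.

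The proof of Theorem~\ref{thm:field} uses two tools from \cite{NV17}: the discrete Reifenberg theorem, and the idea of bounding the distance from planes by the drop of $\theta$. We apply them to a measure weighted by $\theta^q$, on a cube where this measure is extremal. The new step is Lemma~\ref{lem:heavy}. It shows that weak singularities lying near strong ones force a drop in the density of the strong ones.

The building block for Theorem~\ref{thm:example} is a map with one singular point, along whose radii the image spirals for infinite length. It resembles White's example of non-unique tangent maps \cite{Whi92}, and we prove its minimality with the null Lagrangian of Lin \cite{Lin87}. Small copies centered at a dense set of points form a map to Hilbert space. We factor this map through an $8$-manifold and then lift it horizontally to a circle bundle, where each small spiral winds around the whole fiber.

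Our exponent $p$ is not explicit, we do not treat boundary regularity, and the example concerns the Dirichlet energy only. The following remains open.

\begin{quest}
Is every harmonic map from $\Omega$ to a Heisenberg group of dimension at least five continuous on a dense open set?
\end{quest}

Section~\ref{sec:prelim} collects background material and Section~\ref{sec:RH} proves higher integrability. Theorem~\ref{thm:field} is established in Section~\ref{sec:field} and applied to harmonic maps in Section~\ref{sec:reg}. Section~\ref{sec:example} contains the example and can be read independently.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Balls $B(x,r)$ are open and dyadic cubes are half-open. We identify a symmetric matrix $A$ with its bilinear form, abbreviate $A(v)=A(v,v)$, and write $\tr_LA$ for the trace of its restriction to a subspace $L$. The letters $C$ and $c$ denote positive constants which may change from line to line.

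\subsection{Sobolev maps with values in metric spaces}
We refer to \cite{KS93}, \cite{HKST15}, \cite{LW17} for the space $W^{1,2}(\Omega,X)$, for traces and for the parametrized Hausdorff area. A Sobolev map $u$ has a representative which is absolutely continuous on almost every coordinate line. Sobolev maps on adjacent Lipschitz domains can be glued if their traces agree \cite[Theorem 1.12.3]{KS93}.

At almost every point $x$ the map $u$ has an approximate metric derivative $\apmd u_x$, which is a semi-norm on $\R^n$. The energy is
$$E(u)=\int_\Omega e,\qquad e(x)=\I(\apmd u_x),$$
where $\I(s)=n\fint_{S^{n-1}}s^2$ for the Korevaar--Schoen energy and $\I(s)=\max_{S^{n-1}}s^2$ for the Reshetnyak energy. In both cases $\max_{S^{n-1}}s^2\leq\I(s)\leq n\max_{S^{n-1}}s^2$.

For $B(x,r)\subset\Omega$ set
$$T(x,r)=\sum_{j\geq0}\Big((2^{-j}r)^{2-n}\int_{B(x,2^{-j}r)}e\Big)^{1/2}.$$
Embed $X$ isometrically in a Banach space. If $T(x,r)<\infty$ then, by the Poincar\'e inequality, the averages of $u$ over the balls $B(x,2^{-j}r)$ converge. The limit is $\bar u(x)\in X$, and
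\begin{equation}\label{eq:tele}
\fint_{B(x,r)}d(u,\bar u(x))\leq C\,T(x,r).
\end{equation}
Averaging the triangle inequality over $B(x,|x-y|)$ gives
\begin{equation}\label{eq:tele2}
d(\bar u(x),\bar u(y))\leq C\big(T(x,2|x-y|)+T(y,2|x-y|)\big).
\end{equation}

\subsection{Reverse H\"older inequalities and flatness of measures}
We need three known results. The first is the Giaquinta--Modica form of Gehring's lemma \cite[Chapter V, Proposition 1.1]{Gia83}.

\begin{thm}\label{thm:gehring}
There is $\delta_n>0$ with the following property. If $0\leq e\in L^1(U)$ satisfies
$$\fint_{B(x,r/2)}e\leq\delta_n\fint_{B(x,r)}e+b\Big(\fint_{B(x,r)}\sqrt e\Big)^2$$
for all balls $B(x,r)\subset U\subset\R^n$, then \eqref{eq:RH} holds with $\gamma>1$ and $C_0$ depending only on $n$ and $b$.
\end{thm}

For a finite measure $\mu$ on $\R^n$ and a fixed integer $1\leq k<n$ let
$$\beta_\mu(x,\rho)^2=\inf_V\ \rho^{-k-2}\int_{B(x,\rho)}\dist(z,V)^2\,d\mu(z),$$
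the infimum being taken over affine $k$-planes. The next statement is \cite[Theorem 3.4]{NV17} after rescaling.

\begin{thm}\label{thm:reif}
There are $\eta_n,D_n>0$ with the following property. Let $\mu=\sum_jr_j^k\delta_{x_j}$, where the $B(x_j,r_j)$ are finitely many disjoint balls with $r_j\leq R_0$. If
$$\int_{B(y,R)}\int_0^R\beta_\mu(x,\rho)^2\,\frac{d\rho}{\rho}\,d\mu(x)\leq\eta_nR^k$$
for all $y\in\R^n$ and $R\leq2R_0$, then $\mu(B(y,R_0))\leq D_nR_0^k$ for all $y$.
\end{thm}

The last result is due to Azzam and Tolsa \cite{AT15}.

\begin{thm}\label{thm:AT}
Let $F\subset\R^n$ be a Borel set with $\hm^k(F)<\infty$ and let $\mu$ be the restriction of $\hm^k$ to $F$. If $\int_0^1\beta_\mu(x,\rho)^2\,d\rho/\rho<\infty$ for $\mu$-almost every $x$, then $F$ is countably $k$-rectifiable.
\end{thm}

\section{Isoperimetric inequality implies higher integrability}\label{sec:RH}

In this section $X$ has a local quadratic isoperimetric inequality with constants $C_X$ and $l_0$.

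\subsection{Energy filling inequality}
For proper spaces the following lemma is proved in \cite[Section 4.1]{LW16}. We keep the device of passing to $X\times\R^2$ used there, and replace the solution of Plateau's problem by an almost conformal reparametrization.

\begin{lem}\label{lem:fill}
Every loop $c\in W^{1,2}(S^1,X)$ of length at most $l_0$ is the trace of a map in $W^{1,2}(D,X)$ of energy at most $C\int_{S^1}|\dot c|^2$, where $C$ depends only on $C_X$.
\end{lem}

\begin{proof}
By \cite[Lemma 2.6]{LW16} and rescaling of $X$ we may assume that $c$ has unit speed. By \cite[Lemma 3.2]{LW16} and the remark following it, the loop $z\mapsto(c(z),z)$ is the trace of some $v\in W^{1,2}(D,X\times\R^2)$ with $\Area(v)\leq C$. The $\eps$-conformality lemma of Fitzi--Wenger \cite{FW20}, valid for all complete targets, provides a diffeomorphism $\phi$ of $\bar D$ with $E(v\circ\phi)\leq C\Area(v)+1$. By conformal invariance we may assume that $\phi$ preserves orientation and fixes the cube roots of unity.

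Write $\phi(e^{it})=e^{i(t+\psi(t))}$ with $|\psi|\leq2\pi/3$. An arc of length at most $2\pi/3$ is mapped by $\phi$ to an arc of length at most $4\pi/3$. Hence
$$|\psi(t)-\psi(t')|\leq C|\phi(e^{it})-\phi(e^{it'})|+|t-t'|\qquad\text{if }|t-t'|\leq2\pi/3 .$$
The map $\phi|_{S^1}$ is the trace of the $\R^2$-component of $v\circ\phi$, so its $H^{1/2}$-norm is at most $C$. The same then holds for $\psi$, and the harmonic extension $\Psi$ of $\psi$ has $W^{1,2}$-norm at most $C$. On the annulus $\frac12<r<1$ the map
$$re^{it}\longmapsto c\big(e^{i(t+(2r-1)\Psi(re^{it}))}\big)$$
has energy at most $C$ and boundary values $c$ and $c\circ\phi$. We glue it to the $X$-component of $v\circ\phi$.
\end{proof}

\subsection{The reverse H\"older inequality}

\begin{prop}\label{prop:RH}
Let $u\in W^{1,2}(\Omega,X)$ be harmonic. Let $U\subset\Omega$ be open and suppose $r^{2-n}\int_{B(x,r)}e\leq\Lambda_0$ for all balls in $U$. Then \eqref{eq:RH} holds in $U$, with $\gamma>1$ and $C_0$ depending only on $n$, $C_X$ and $\Lambda_0/l_0^2$.
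\end{prop}

\begin{proof}
Rescale a given ball in $U$ to $B=B(0,4\sqrt n)$. Let $h\leq\frac12$ be the reciprocal of an integer. We show that
\begin{equation}\label{eq:cacc}
\int_{B(0,1)}e\leq Ch\int_Be+C_h\Big(\int_B\sqrt e\Big)^2,
\end{equation}
with $C$ independent of $h$. For small $h$, a covering argument turns this into the hypothesis of Theorem~\ref{thm:gehring}.

For $y\in[-1,1]^n$ let $Q=y+[-2,2]^n$, so that $B(0,1)\subset Q\subset B$. Subdivide $\partial Q$ into a cubical complex with side length $h$. It has at most $Ch^{1-n}$ cells. For almost every $y$, the restriction of $u$ to each cell $\sigma$ is a Sobolev map whose speed in the coordinate directions is at most $\sqrt e$. Moreover, the traces of these restrictions, and of $u|_Q$, are the restrictions of $u$ to the faces. By Fubini's theorem we can choose such a $y$ with
$$\sum_{\dim\sigma\geq1}h^{n-1-\dim\sigma}\int_\sigma e\leq C\int_Be,\qquad L:=\sum_{\dim\sigma=1}\int_\sigma\sqrt e\leq Ch^{2-n}\int_B\sqrt e .$$
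If $3L>l_0$ then $\int_B\sqrt e\geq ch^{n-2}l_0$, and \eqref{eq:cacc} follows from $\int_Be\leq C\Lambda_0$. So assume $3L\leq l_0$.

Let $x_0\in X$ be the image of one vertex. We construct a map $v$ on $\partial Q\times[0,h]$ which equals $u$ on $\partial Q\times\{0\}$ and $x_0$ on $\partial Q\times\{h\}$. It is defined on $\sigma\times[0,h]$ by induction on $\dim\sigma$, and we denote its energy there by $E_\sigma$.

If $\sigma$ is a vertex we use a constant speed curve of length at most $L$ from $u(\sigma)$ to $x_0$. Such a curve exists in the image of the $1$-skeleton. If $\sigma$ is an edge then $v$ is already defined on the boundary of the square $\sigma\times[0,h]$, where it is a loop of length at most $3L$. Lemma~\ref{lem:fill} extends it with
$$E_\sigma\leq Ch\int_\sigma e+CL^2 .$$
If $\dim\sigma\geq2$ we extend the boundary values so that they are constant on rays from the center of the cube $\sigma\times[0,h]$. This cube has dimension at least three and the boundary values have matching traces. So the extension is a Sobolev map with the prescribed trace, and
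$$E_\sigma\leq Ch\int_\sigma e+Ch\sum_\tau E_\tau,$$
where $\tau$ runs through the facets of $\sigma$. Summing up, we obtain
$$E(v)\leq C\sum_{\dim\sigma\geq1}h^{n-\dim\sigma}\int_\sigma e+Ch^{-1}L^2\leq Ch\int_Be+C_h\Big(\int_B\sqrt e\Big)^2.$$
The map $(z,t)\mapsto y+(1-t)(z-y)$ identifies $\partial Q\times[0,h]$ with a collar in $Q$, with biLipschitz constant independent of $h$. Extending $v$ by $x_0$ inside the collar gives a competitor for $u|_Q$. This proves \eqref{eq:cacc}.
\end{proof}

\section{The density estimate for stationary fields}\label{sec:field}

In this section $k=n-3$, and constants depend only on $n,\gamma,C_0$ unless indicated otherwise. All balls on which $A$ is integrated are understood to have closure in $U$.

\subsection{Monotonicity}\label{sec:mono}
Here $A$ is any stationary field. By approximation, \eqref{eq:stat} holds for Lipschitz fields $\xi$ with compact support. Let $P$ be an orthogonal projection. The field $\xi(y)=(r^2-|y|^2)_+Py$ gives
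\begin{equation}\label{eq:test}
\int_{B(0,r)}(r^2-|y|^2)\big(e\tr P-2\langle A,P\rangle\big)\,dy=\int_{B(0,r)}\big(2e\,|Py|^2-4A(y,Py)\big)\,dy .
\end{equation}
For $P=\mathrm{id}$, and with an arbitrary center, this says that
$$r\,\partial_r\theta(x,r)=4r^{-n}\int_{B(x,r)}A_y(y-x)\,dy .$$
Thus $\theta(x,r)$ is non-decreasing in $r$, and
\begin{equation}\label{eq:drop}
r^{-n}\int_{B(x,r)}A_y(y-x)\,dy\leq C\big(\theta(x,2r)-\theta(x,r)\big).
\end{equation}
The field $\xi(y)=(r^2-|y-x|^2)_+v$, with $v\in\R^n$ fixed, gives for the derivative in $x$
\begin{equation}\label{eq:grad}
\partial_v\theta(x,r)=2r^{-n}\int_{B(x,r)}e\,\langle y-x,v\rangle\,dy=4r^{-n}\int_{B(x,r)}A_y(y-x,v)\,dy .
\end{equation}
Finally, the definition of $\theta$ implies
\begin{equation}\label{eq:comp}
\begin{gathered}
\theta(x,r)\leq r^{2-n}\int_{B(x,r)}e\leq2^n\,\theta(x,2r),\\
\theta(x,r)\leq2(R/r)^{n-1}\,\theta(x',R)\quad\text{if }B(x,r)\subset B(x',R).
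\end{gathered}
\end{equation}

\subsection{Points of almost constant density lie near a plane}
From now on we assume \eqref{eq:RH}. Put $\kappa=n+6$ and define the relative drop
$$N(x,r)=1-\frac{\theta(x,r)}{\theta(x,\kappa r)}\in[0,1],$$
with $N=1$ if the denominator vanishes. The next lemma is the only place where \eqref{eq:RH} is used.

\begin{lem}\label{lem:nondeg}
There are $\delta_0,c>0$ such that $N(x,r)\leq\delta_0$ implies
$$r^{2-n}\int_{B(x,r)}\tr_LA\geq c\,\theta(x,\kappa r)$$
for every linear subspace $L$ of dimension $n-2$.
\end{lem}

\begin{proof}
Let $x=0$, $r=1$, $B=B(0,1)$ and $\Theta=\theta(0,\kappa)$. Let $P$ be the projection onto $L^\perp$. If $\delta_0\leq\frac12$ then $\int_Be\geq\Theta/2$, while $\int_{B(0,2)}e\leq C\Theta$. By \eqref{eq:RH} and H\"older's inequality, the integral of $e$ over $B\cap\{|Py|<\tau\}$ is at most $C\tau^{2-2/\gamma}\Theta$. Fixing $\tau$ small, we obtain $\int_Be|Py|^2\geq c\Theta$. By \eqref{eq:drop},
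$$\int_B|A(y,Py)|\leq\Big(\int_BA(y)\Big)^{1/2}\Big(\int_Be\Big)^{1/2}\leq C\sqrt{\delta_0}\,\Theta .$$
Since $e\tr P-2\langle A,P\rangle=2\tr_LA$, the claim follows from \eqref{eq:test} if $\delta_0$ is small.
\end{proof}

Let $\nu$ be a non-zero finite measure with bounded support and barycenter $b$. Let $\lambda_1\geq\dots\geq\lambda_n$ be the eigenvalues of $\int(z-b)\otimes(z-b)\,d\nu(z)$, with orthonormal eigenvectors $v_j$. We call $V=b+\spn(v_1,\dots,v_k)$ a \emph{best plane} of $\nu$. For every $y$ we have
\begin{equation}\label{eq:inertia}
\int A_y(y-z)\,d\nu(z)=\nu(\R^n)\,A_y(y-b)+\sum_{j=1}^n\lambda_jA_y(v_j).
\end{equation}
The following is a variant of the $L^2$ approximation theorem of \cite{NV17}. Its constant does not depend on the size of $\theta$.

\begin{lem}\label{lem:flat}
If $\nu$ is concentrated on $B(x,r)$ and $V$ is a best plane of $\nu$ then
$$\int\dist(z,V)^2\,d\nu(z)\leq Cr^2\int N(z,r)\,d\nu(z).$$
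\end{lem}

\begin{proof}
Let $r=1$. We may assume that some $x'\in B(x,1)$ has $N(x',1)\leq\delta_0$, since otherwise the claim holds with $C=4/\delta_0$. For $z\in B(x,1)$, \eqref{eq:drop} and \eqref{eq:comp} give
\begin{align*}
\int_{B(x',1)}A_y(y-z)\,dy&\leq C\big(\theta(z,6)-\theta(z,3)\big)\\
&\leq C\,\theta(z,6)\,N(z,1)\leq C\,\theta(x',\kappa)\,N(z,1).
\end{align*}
Integrate in $z$, and apply \eqref{eq:inertia} and Lemma~\ref{lem:nondeg} with $L=\spn(v_1,\dots,v_{n-2})$. This yields $\lambda_{n-2}\leq C\int N(z,1)\,d\nu$. The left hand side of the claim equals $\lambda_{n-2}+\lambda_{n-1}+\lambda_n\leq3\lambda_{n-2}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:field}}
If $n=3$ we pass to the stationary field $A\oplus0$ on $U\times\R$. It satisfies \eqref{eq:RH} with a new constant, and its density $\tilde\theta$ obeys $c\,\theta(x,r/2)\leq\tilde\theta((x,t),r)\leq C\theta(x,r)$. We may therefore assume $k\geq1$. By monotonicity we may also assume that $\ell(Q)/r$ is a power of $2$.

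Fix a translate of the lattice $r\mathbb Z^n$ and call its points in $Q$ \emph{nodes}. For an exponent $q\geq2$, to be chosen later, set
$$\nu=\sum_{z\text{ node}}\theta(z,r)^q\,r^k\,\delta_z .$$
Let $M$ be the least number such that
\begin{equation}\label{eq:M}
\nu(Q')\leq M\,\Lambda(Q')^q\,\ell(Q')^k
\end{equation}
for all dyadic subcubes $Q'\subset Q$ with $\ell(Q')\geq r$. The average of $r^3\nu(Q)$ over all translates of the lattice is $\int_Q\theta(x,r)^q\,dx$. So it suffices to bound $M$.

Assume $M>0$. Replace $Q$ by a subcube with positive mass for which equality holds in \eqref{eq:M}, and discard the nodes outside it. After rescaling and multiplying $A$ by a constant we have
$$\ell(Q)=1,\qquad\Lambda(Q)=1,\qquad\nu(Q)=M .$$
In particular $\theta(z,\rho)\leq1$ for $z\in Q$ and $\rho\leq1$. Covering a ball by dyadic cubes with side length in $(\rho/2,\rho]$, we deduce from \eqref{eq:M} and \eqref{eq:comp} that
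\begin{equation}\label{eq:upper}
\nu(B(x,5\rho))\leq CM\rho^k\min\{1,C\theta(x,\kappa\rho)\}^q\qquad\text{for }x\in Q,\ r\leq\rho\leq1/\kappa .
\end{equation}
Likewise $\nu(B(x,\rho))\leq CM\rho^k$ for all $x\in\R^n$ and $\rho\geq r$. Here and below, $C$ does not depend on $q$.

For $\eps\in(0,\frac12)$ let $N_\eps(z,\rho)$ equal $N(z,\rho)$ if $\theta(z,\rho)\geq1-\eps$, and $0$ otherwise. Monotonicity gives, for every node $z$,
\begin{equation}\label{eq:dini}
\int_0^{1/\kappa}\theta(z,\kappa\rho)N(z,\rho)\,\frac{d\rho}\rho\leq C,\qquad\int_0^{1/\kappa}N_\eps(z,\rho)\,\frac{d\rho}\rho\leq C\eps .
\end{equation}
Consider the balls $B(x,\rho)$ for which $x$ is a node and $r\leq\rho\leq1/\kappa$. Such a ball is called \emph{heavy} if $\nu(B(x,\rho))\geq\eps M\rho^k$, and \emph{light} otherwise.

\begin{lem}\label{lem:heavy}
For every $\eps\in(0,\frac12)$ there is $C_\eps$ with the following property. Let $\delta\in(0,\eps/2)$, and suppose that $q$ and $M$ are sufficiently large in terms of $\eps$ and $\delta$. Then every heavy ball $B=B(x,\rho)$ satisfies
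$$\nu\big(\{z\in B:\theta(z,\rho)<1-\eps\}\big)\leq C_\eps\int_BN_\delta(z,\rho)\,d\nu(z)+C_\eps\,r\rho^{k-1}.$$
\end{lem}

It is essential that $C_\eps$ depends neither on $\delta$ nor on $q$.

\begin{proof}
Rescale lengths so that $\rho=1$, keeping the values of $\theta$ and $M$. The ball $B$ contains at most $Cr^{-n}$ nodes, so $\eps M\leq\nu(B)\leq Cr^{-3}$. Hence $r$ is as small as we wish in terms of $\eps$ and $\delta$. Since $\theta(x,\kappa)\leq1$ we have $\int_{B(x,4)}e\leq C$. By \eqref{eq:grad}, the function $\theta(\cdot,1)$ is therefore $C$-Lipschitz on $B(x,2)$.

\smallskip
\emph{Step 1: the points of high density span a plane.} Let $\nu'$ be the restriction of $\nu$ to $\{z\in B:\theta(z,1)\geq1-\delta\}$. The remaining nodes of $B$ lie in dyadic cubes $Q'$ which have side length comparable to $\delta$ and satisfy $\Lambda(Q')\leq1-\delta/2$. By \eqref{eq:M} their total mass is at most $C\delta^{-3}(1-\delta/2)^qM$. For large $q$ we thus have $\nu'(B)\geq\eps M/2$. Put
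$$w=\frac1M\int N(z,1)\,d\nu'(z).$$
Since $\nu(B)\leq CM$, we may assume that $w$ is small in terms of $\eps$.

Let $b$, $\lambda_j$, $v_j$ and $V$ be associated with $\nu'$. For $r\leq t\leq1$, the $t$-neighborhood of a $(k-1)$-plane meets $B$ in a set of $\nu$-measure at most $CMt$. With $t=c\eps$ this shows $\lambda_k\geq c\eps^3M$. Define
$$f(y)=A_y(y-b)+\sum_{j\leq k}A_y(v_j).$$
For a node $z\in B$, \eqref{eq:drop} gives $\int_{B(x,2)}A_y(y-z)\,dy\leq CN(z,1)$. So \eqref{eq:inertia} implies
\begin{equation}\label{eq:f}
\int_{B(x,2)}f\leq C_\eps w .
\end{equation}

\emph{Step 2: the points of low density are far from this plane.} By \eqref{eq:grad} and \eqref{eq:f}, the derivatives of $\theta(\cdot,1)$ in unit directions parallel to $V$ are bounded by $C_\eps\sqrt w$ on $B$. Hence, for $z,z'\in B$,
$$|\theta(z,1)-\theta(z',1)|\leq C_\eps\sqrt w+C\dist(z,V)+C\dist(z',V).$$
By Lemma~\ref{lem:flat} there is $z'\in B$ with $\theta(z',1)\geq1-\eps/2$ and $\dist(z',V)\leq C_\eps\sqrt w$. Let $F$ be the set of nodes $z\in B$ with $\theta(z,1)<1-\eps$. As $w$ is small, every $z\in F$ satisfies $\dist(z,V)\geq c\eps$.

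For $z\in F$ the space $L=\spn(v_1,\dots,v_k,z-b)$ thus has dimension $n-2$. On $B(z,s)$ we have $A_y(z-b)\leq2A_y(y-b)+2s^2e(y)$, and consequently $\tr_LA\leq C_\eps(f+s^2e)$. We insert this in Lemma~\ref{lem:nondeg} and absorb the second term by \eqref{eq:comp}. This gives $s_0\in(0,1)$, depending on $\eps$, such that
\begin{equation}\label{eq:sat}
s^{n-2}\,\theta(z,\kappa s)\leq C_\eps\int_{B(z,s)}f\qquad\text{if }z\in F,\ s\leq s_0,\ N(z,s)\leq\delta_0 .
\end{equation}

\emph{Step 3: a stopping time.} We may assume $r\leq s_0$. Fix $q_0$ with $(1-\delta_0)^{q_0}\leq\kappa^{-4}$ and let $q\geq q_0+1$. For $z\in F$ let $s_z=\kappa^{-j}s_0$, where $j\geq0$ is the first index for which $\kappa^{-j}s_0<r$ or $N(z,\kappa^{-j}s_0)\leq\delta_0$. At each earlier index the density decreases by the factor $1-\delta_0$ at least. Therefore
$$\theta(z,\kappa s_z)^{q_0}\leq(1-\delta_0)^{jq_0}\leq(s_z/s_0)^4 .$$
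If $s_z<r$ then $r\leq\kappa s_z$, and the node $z$ has mass at most $C_\eps r^{k+4}$. All such nodes together have mass at most $C_\eps r^{k+4-n}=C_\eps r$. If $s_z\geq r$ then \eqref{eq:upper} and \eqref{eq:sat} give
$$\nu(B(z,5s_z))\leq CMs_z^k\,\theta(z,\kappa s_z)^{q_0+1}\leq C_\eps Ms_z^{n-2}\,\theta(z,\kappa s_z)\leq C_\eps M\int_{B(z,s_z)}f .$$
By the Vitali covering lemma and \eqref{eq:f}, these nodes have total mass at most $C_\eps Mw$. Hence $\nu(F)\leq C_\eps Mw+C_\eps r$, as claimed.
\end{proof}

We now verify the hypothesis of Theorem~\ref{thm:reif} for a multiple of $\nu$. If $x$ is a node and $\rho\leq r$ then $\beta_\nu(x,\rho)=0$. On a heavy ball we apply Lemma~\ref{lem:flat} to the part of $\nu$ where $\theta(\cdot,\rho)\geq1-\eps$, and Lemma~\ref{lem:heavy} to the rest. This gives
\begin{equation}\label{eq:bheavy}
\beta_\nu(x,\rho)^2\leq\rho^{-k}\int_{B(x,\rho)}\big(CN_\eps+C_\eps N_\delta\big)(z,\rho)\,d\nu(z)+C_\eps\frac r\rho .
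\end{equation}
On a light ball Lemma~\ref{lem:flat} gives
\begin{equation}\label{eq:blight}
\beta_\nu(x,\rho)^2\leq C\rho^{-k}\int_{B(x,\rho)}N(z,\rho)\,d\nu(z).
\end{equation}
Given a node $z$, consider the set of nodes $x\in B(z,\rho)$ for which $B(x,\rho)$ is light. It is covered by $C$ light balls of radius $\rho$, so its mass is at most $C\eps M\rho^k$. By \eqref{eq:upper} its mass is also at most $CM\rho^k\theta(z,\kappa\rho)^2$. It is therefore at most the geometric mean $C\sqrt\eps\,M\rho^k\,\theta(z,\kappa\rho)$.

Integrate \eqref{eq:bheavy} and \eqref{eq:blight} in $x$ and $\rho$, exchange the integrations in $x$ and $z$, and use \eqref{eq:dini}. For all $y\in\R^n$ and $R\leq1/\kappa$ we obtain
\begin{equation}\label{eq:carleson}
\int_{B(y,R)}\int_0^R\beta_\nu(x,\rho)^2\,\frac{d\rho}\rho\,d\nu(x)\leq\Big(C\sqrt\eps+C_\eps\delta+\frac{C_\eps}M\Big)M^2R^k .
\end{equation}

Let $R_0=1/(2\kappa)$. There is $D'$, depending only on $n$, such that every measure on $Q$ which satisfies the conclusion of Theorem~\ref{thm:reif} has mass at most $D'$. The measure $\mu=2D'\nu/M$ has mass $2D'$. If $M$ is large then its atoms have masses $r_z^k$ with $r_z\leq\min\{r/2,R_0\}$, so $\mu$ is of the form required in Theorem~\ref{thm:reif}. Passing from $\nu$ to $\mu$ multiplies the left hand side of \eqref{eq:carleson} by $(2D'/M)^2$.

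Choose first $\eps$ and then $\delta$ so that $4D'^2(C\sqrt\eps+C_\eps\delta)\leq\eta_n/2$. Then choose $q$ as in Lemma~\ref{lem:heavy}. If $M$ exceeded a constant depending only on $n,\gamma,C_0$, Theorem~\ref{thm:reif} would apply to $\mu$ and give $2D'\leq D'$. Hence $M$ is bounded by this constant, and Theorem~\ref{thm:field} is proved. \qed

\section{Regularity of harmonic maps}\label{sec:reg}

\subsection{The stationary field of a harmonic map}
The next lemma holds for every complete target and for both energies.

\begin{lem}\label{lem:stress}
The energy density $e$ of a harmonic map $u\in W^{1,2}(\Omega,X)$ is the trace of a stationary field on $\Omega$.
\end{lem}

\begin{proof}
For a matrix $H$ put $F_x(H)=\I(\apmd u_x\circ H)$. The function $F_x$ is convex and satisfies $F_x(tHO)=t^2F_x(H)$ for orthogonal $O$. Moreover, $0\leq F_x(H)\leq Ce(x)|H|^2$. Let $F_x'(H)$ be its one-sided derivative at the identity in the direction $H$. Then $F_x'$ is sublinear and $|F_x'(H)|\leq Ce(x)|H|$.

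Let $\xi\in C_c^\infty(\Omega,\R^n)$ and $\phi_t=\mathrm{id}-t\xi$. For small $t>0$,
$$E(u)\leq E(u\circ\phi_t^{-1})=\int F_x\big((\nabla\phi_t)^{-1}\big)\det\nabla\phi_t\,dx .$$
Differentiation from the right at $t=0$ gives $\int e\dv\xi\leq\int F_x'(\nabla\xi)\,dx$. By the Hahn--Banach theorem, the functional $\nabla\xi\mapsto\int e\dv\xi$ extends to a linear functional on the matrix fields in $L^1(e\,dx)$ which is dominated by $H\mapsto\int F_x'(H(x))\,dx$. The extension is bounded, so it has the form $H\mapsto\int2\langle A,H\rangle$ with $|A|\leq Ce$. Thus \eqref{eq:stat} holds.

Testing with constant matrices multiplied by indicator functions shows that, for almost every $x$,
$$2\langle A_x,H\rangle\leq F_x'(H)\qquad\text{for all }H .$$
The choices $H=\pm\mathrm{id}$ give $\tr A=e$. For antisymmetric $H$ we have $F_x'(H)=0$, so $A$ is symmetric. Finally, let $H=-v\otimes v$ with $|v|=1$. Then $\mathrm{id}+2H$ is orthogonal, so $F_x'(H)\leq0$ by convexity, and hence $A_x(v)\geq0$.
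\end{proof}

\subsection{Proofs of the regularity results}
Let $u$ and $K$ be as in Theorem~\ref{thm:main}. Choose a compact neighborhood $K'$ of $K$ and an open set $U\supset K'$ with $\bar U\subset\Omega$. By Lemma~\ref{lem:stress} and Section~\ref{sec:mono}, the quantity $r^{2-n}\int_{B(x,r)}e$ is uniformly bounded for the balls in $U$. Proposition~\ref{prop:RH} gives \eqref{eq:RH} in $U$. By Theorem~\ref{thm:field} there are $q$, $C$ and $R_0>0$, now depending on $u$ and $K$, such that
\begin{equation}\label{eq:final}
\int_{B(y,R)}\theta(x,r)^q\,dx\leq CR^{n-3}r^3\qquad\text{for }y\in K',\ 0<r\leq R\leq2R_0 .
\end{equation}
By \eqref{eq:comp} we have $\theta(\cdot,2r)\geq c\,\theta(x,r)$ on $B(x,r)$. Considering a maximal $2r$-separated subset, we conclude the following for $y\in K$ and $r\leq R\leq R_0$:
\begin{equation}\label{eq:cover}
\begin{gathered}
\text{the set }\{x\in K\cap B(y,R):\theta(x,r)\geq\lambda\}\text{ is covered by}\\
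\text{at most }C\lambda^{-q}(R/r)^{n-3}\text{ balls of radius }2r .
\end{gathered}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:dim}]
Let $p=2q$. By \eqref{eq:final}, \eqref{eq:comp} and Minkowski's inequality, $\|T(\cdot,r)\|_{L^p(K')}\leq Cr^{3/p}$ for small $r$. Statement (i) now follows from \eqref{eq:tele2}.

Let $r_j=2^{-j}R_0$. By \eqref{eq:cover}, the set $\{x\in K:\theta(x,r_j)\geq r_j^{2\alpha}\}$ lies in a union $G_j$ of at most $Cr_j^{3-n-p\alpha}$ balls of radius $2r_j$. If $s>n-3+p\alpha$ then $\sum_j\hm^s_\infty(G_j)<\infty$. Let $G=\bigcup_{j\geq j_0}G_j$, with $j_0$ so large that $\hm^s_\infty(G)<\eps$. On the compact set $K\setminus G$ we have $T(x,r)\leq Cr^\alpha$ for all small $r$, uniformly in $x$. By \eqref{eq:tele2} this proves (ii).

Let $S$ be the set of points at which the estimate of the corollary fails for every $\alpha>0$. By \eqref{eq:tele}, $S\cap K$ is contained in each of the sets $G$ just constructed. Hence $\hm^s_\infty(S\cap K)=0$ for all $s>n-3$. Since $K$ was arbitrary, $S$ has dimension at most $n-3$.
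\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rect}]
Let $k=n-3$. By monotonicity and \eqref{eq:comp}, $\Sigma$ is a countable union of compact sets of the form
$$F=\{x\in K:\theta(x,r)\geq\lambda\text{ for all }r\leq R_0\},\qquad\lambda>0 .$$
By \eqref{eq:cover}, $\hm^k(F\cap B(y,R))\leq C\lambda^{-q}R^k$ for $y\in K$ and $R\leq R_0$. If $n=3$ this says that $F$ is finite. Otherwise let $\mu$ be the restriction of $\hm^k$ to $F$. For small $R$, Lemma~\ref{lem:flat} and Fubini's theorem give
$$\int\!\!\int_0^R\beta_\mu(x,\rho)^2\frac{d\rho}\rho\,d\mu(x)\leq C\lambda^{-q-1}\int\!\!\int_0^R\big(\theta(z,\kappa\rho)-\theta(z,\rho)\big)\frac{d\rho}\rho\,d\mu(z).$$
The right hand side is finite because $\theta$ is bounded and monotone. Theorem~\ref{thm:AT} shows that $F$ is rectifiable.
\end{proof}

\section{A nowhere continuous harmonic map}\label{sec:example}

In this section $B$ is the unit ball of $\R^3$ and $E$ is the Dirichlet energy on $B$.

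\subsection{A spiraling singularity}
For $t\geq1$ set
$$R(t)=\big(1+t^{-1}+\tfrac12t^{-2}\big)^{1/2},\qquad\varphi(t)=\int_1^t\big(\tau^{-2}-R'(\tau)^2\big)^{1/2}\,d\tau .$$
Since $|R'(t)|<t^{-2}$, the function $\varphi$ is smooth and non-negative, and it tends to infinity with $t$. For $0<|x|<3$ define
$$w(x)=\Big(R(t)\frac x{|x|},\ e^{i\varphi(t)}\Big)\in\R^3\times\mathbb C=\R^5,\qquad t=\log\frac9{|x|}.$$
For $a\in B$ write $w_a(x)=w(x-a)$ and $\varphi_a(x)=\varphi(\log(9/|x-a|))$. Both are bounded in $W^{1,2}(B)$ uniformly in $a$. Let $Y$ be the closure of $w(\{0<|x|\leq2\})$.

\begin{lem}\label{lem:model}
There is a constant $C_1$ such that every $v\in W^{1,2}(B,\R^5)$ with the same trace as $w_a$ satisfies
$$E(w_a)\leq E(v)+C_1\int_{\{v\notin Y\}}|\nabla v|^2 .$$
\end{lem}

\begin{proof}
Let $\psi\colon\R^5\to\R^3$ be smooth with compact support, and such that
$$\psi(y,z)=(2|y|^2-1)^{1/4}\,\frac y{|y|}$$
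near the set $\{1\leq|y|\leq2,\ |z|=1\}$. For a $3\times3$ matrix $P$ let $J(P)=(\tr P)^2-\tr(P^2)$. This is a sum of $2\times2$ minors, so $\int_BJ(\nabla(\psi\circ v))$ depends only on the trace of $v$. Clearly $J(\nabla(\psi\circ v))\leq C_1|\nabla v|^2$ for some $C_1$. It thus suffices to prove that
\begin{equation}\label{eq:calib}
J(\nabla(\psi\circ v))\leq|\nabla v|^2\qquad\text{almost everywhere on }\{v\in Y\},
\end{equation}
with equality for $v=w_a$.

Write $\psi\circ v=\rho\sigma$ with $\rho>0$ and $|\sigma|=1$. At a given point choose orthonormal coordinates of $\R^3$ in which $\sigma=(0,0,1)$. Then
\begin{align*}
J(\nabla(\rho\sigma))&=2\rho^2(\partial_1\sigma_1\,\partial_2\sigma_2-\partial_2\sigma_1\,\partial_1\sigma_2)\\
&\quad+2\rho\big(\partial_3\rho\,(\partial_1\sigma_1+\partial_2\sigma_2)-\partial_1\rho\,\partial_3\sigma_1-\partial_2\rho\,\partial_3\sigma_2\big)\\
&\leq\rho^2|\nabla\sigma|^2+\sqrt2\,|\nabla(\rho^2)|\,|\nabla\sigma| .
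\end{align*}
The set $Y$ lies in the union of the submanifolds
$$Y_0=S^2\times S^1,\qquad Y_1=\{(R(t)\sigma,e^{i\varphi(t)}):\ t>1,\ \sigma\in S^2\}.$$
Almost everywhere on $\{v\in Y_i\}$ the partial derivatives of $v$ are tangent to $Y_i$. On $Y_0$ we have $\rho=1$, and \eqref{eq:calib} follows. On $Y_1$ we have $\rho^2=1+t^{-1}$, and therefore
\begin{align*}
J(\nabla(\rho\sigma))&\leq(1+t^{-1})|\nabla\sigma|^2+\sqrt2\,t^{-2}|\nabla t|\,|\nabla\sigma|\\
&\leq R(t)^2|\nabla\sigma|^2+t^{-2}|\nabla t|^2=|\nabla v|^2 .
\end{align*}
For $v=w_a$ both sides of \eqref{eq:calib} equal $2(1+t^{-1}+t^{-2})/|x-a|^2$.
\end{proof}

\subsection{A dense set of singularities in eight dimensions}
Let $a_1,a_2,\dots$ be distinct points which are dense in $B$. Let $\M\subset\R^9$ be a smooth closed convex hypersurface which contains $\bar B\times\{0\}$. Sup norms $\|\cdot\|$ of tensors on $\M$ refer to the induced metric $g_0$. We regard the spaces $H_j=\R^9\oplus(\R^5)^j$ as increasing subspaces of the Hilbert sum $H=\R^9\oplus\R^5\oplus\R^5\oplus\cdots$. Let $\Pi_0\colon\M\to H_0$ be the inclusion, and put $u_0(x)=(x,0)$, $\omega_0=0$ and $f_0=0$.

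\begin{lem}\label{lem:induct}
For $j\geq1$ there are numbers $\eps_j,\lambda_j\in(0,4^{-j})$, smooth maps $\Pi_j\colon\M\to H_j$, smooth $1$-forms $\omega_j$ on $\M$, and smooth maps
$$(u_j,f_j)\colon\bar B\setminus\{a_1,\dots,a_j\}\to\M\times\R$$
with the following properties, where $g_j$ is the pull-back of the Euclidean metric under $\Pi_j$.
\begin{enumerate}
\item[(a)] $\Pi_j\circ u_j=U_j:=(u_0,\eps_1w_{a_1},\dots,\eps_jw_{a_j})$ and $u_j^*\omega_j=df_j$.
\item[(b)] Each of $\|g_j-g_{j-1}\|$, $\|\omega_j-\omega_{j-1}\|$, $\|\Pi_j-\Pi_{j-1}\|$, $\|u_j-u_{j-1}\|$ and $\|f_j-f_{j-1}-\lambda_j\varphi_{a_j}\|$ is at most $4^{-j}$.
\item[(c)] On $\partial B$ we have $u_j=u_0$, and $f_j-f_{j-1}$ is $4^{-j}$-Lipschitz there.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose the objects with index $j-1$ have been constructed, and let $a=a_j$. By (b), $g_{j-1}$ is a Riemannian metric. By (a), the first three components of $\Pi_{j-1}$ form a smooth left inverse of $u_{j-1}$. Hence $u_{j-1}$ is an immersion, and $u_{j-1}(x)$ is close to $u_{j-1}(a)$ only if $x$ is close to $a$. We can thus choose coordinates $(x,y)\in\R^3\times\R^5$ on $\M$ near $u_{j-1}(a)$ such that:
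\begin{itemize}
\item $u_{j-1}(x)=(x,0)$ for $x$ near $a$, and no other points are mapped into the chart;
\item at $(a,0)$ the vectors $\partial/\partial y_i$ are $g_{j-1}$-orthonormal and orthogonal to the $x$-directions.
\end{itemize}

We first rotate the $y$-directions slowly into the new summand $\R^5$. Put $\varrho=|(x-a,y)|$. Given a small $\eta>0$, choose $r\in(0,\eta)$ and a smooth function $\vartheta(\varrho)\in[0,\pi/2]$ with
$$\vartheta=\pi/2\ \text{ for }\varrho\leq r,\qquad\vartheta=0\ \text{ for }\varrho\geq\eta,\qquad\varrho\,|\vartheta'(\varrho)|\leq\eta .$$
Define
$$\tilde\Pi(x,y)=\big(\Pi_{j-1}(x,y\cos\vartheta),\ y\sin\vartheta\big)\in H_{j-1}\oplus\R^5,$$
and $\tilde\Pi=(\Pi_{j-1},0)$ outside the chart. The terms of $d\tilde\Pi$ which contain $d\vartheta$ are $O(\eta)$. By the choice of coordinates and $\cos^2\vartheta+\sin^2\vartheta=1$, the metric induced by $\tilde\Pi$ is therefore $g_{j-1}+O(\eta)$. Also $\|\tilde\Pi-\Pi_{j-1}\|=O(\eta)$.

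Next we make the form exact near $(a,0)$. By (a) there is a linear function $l$ such that $S(x,y)=f_{j-1}(x)+l(y)$ satisfies $dS=\omega_{j-1}$ at $(a,0)$. The form
$$\tilde\omega=\omega_{j-1}+\sin\vartheta\cdot(dS-\omega_{j-1})$$
equals $dS$ on $\{\varrho\leq r\}$ and differs from $\omega_{j-1}$ by $O(\eta)$. It still satisfies $u_{j-1}^*\tilde\omega=df_{j-1}$.

Now we insert the singularity. Let $\zeta\in C_c^\infty(B(a,r/2))$ equal $1$ near $a$. For small $\eps>0$ put
$$u_j(x)=\big(x,\ \eps\,\zeta(x)\,w_a(x)\big)\qquad\text{on }B(a,r/2),$$
and $u_j=u_{j-1}$ elsewhere. The modification takes place inside $\{\varrho\leq r\}$, so
$$\tilde\Pi\circ u_j=(U_{j-1},\eps\zeta w_a),\qquad u_j^*\tilde\omega=d\big(f_{j-1}+\eps\,l(\zeta w_a)\big).$$
Let $\chi\colon\M\to\R^3$ consist of the first three components of $\tilde\Pi$, so that $\chi\circ u_j$ is the identity. Let $W\colon\R^3\to\R^5$ be a smooth map which equals $(1-\zeta)w_a$ on $\bar B$. Then
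$$\Pi_j=\tilde\Pi+(0,\eps\,W\circ\chi)$$
satisfies $\Pi_j\circ u_j=(U_{j-1},\eps w_a)$. In particular, the last complex component $z$ of $\Pi_j$ satisfies $z\circ u_j=\eps e^{i\varphi_a}$. For $\lambda>0$ put
$$\omega_j=\tilde\omega+\lambda\eps^{-2}\operatorname{Im}(\bar z\,dz),\qquad f_j=f_{j-1}+\eps\,l(\zeta w_a)+\lambda\varphi_a .$$
Then (a) holds with $\eps_j=\eps$. We obtain (b) and (c) by choosing first $\eta$, then $\eps$, and finally $\lambda=\lambda_j$ sufficiently small.
\end{proof}

We pass to the limit. By (b), the metrics $g_j$ converge uniformly to a continuous Riemannian metric $g$, and the forms $\omega_j$ to a continuous form $\omega$. The maps $\Pi_j$ converge uniformly to a map $\Pi\colon\M\to H$ which is $1$-Lipschitz for the distance induced by $g$. The maps $u_j$ converge uniformly outside $\{a_1,a_2,\dots\}$ to a map $u_\infty$ with
$$\Pi\circ u_\infty=U:=(u_0,\eps_1w_{a_1},\eps_2w_{a_2},\dots).$$
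By (a), the energy of $u_j$ with respect to $g_j$ is $E(U_j)\leq E(U)<\infty$. Isolated points are removable, so the $u_j$ are bounded in $W^{1,2}$ and converge weakly. Lower semi-continuity gives
\begin{equation}\label{eq:lsc}
\int_B|\nabla u_\infty|_g^2\leq E(U).
\end{equation}
By (a) and (b), the functions $f_j$ converge weakly in $W^{1,2}(B)$ to a function $f$ with
\begin{equation}\label{eq:horizontal}
df=u_\infty^*\omega,\qquad f\geq\sum_j\lambda_j\varphi_{a_j}-1 .
\end{equation}
By (c), the traces of $u_\infty$ and $f$ are Lipschitz.

\subsection{Proof of Theorem~\ref{thm:example}}
Let $\tau$ be the angular coordinate on $S^1$, and equip $\M\times S^1$ with the continuous Riemannian metric
$$g+(d\tau-\omega)^2 .$$
By Nash's theorem, a closed manifold with a continuous Riemannian metric has an isometric $C^1$ embedding in some $\R^m$, see \cite{Nas54} and \cite[Section 2.4.9]{Gro86}. We identify $\M\times S^1$ with its image $\M'\subset\R^m$ and define
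$$\hat u=(u_\infty,e^{if})\in W^{1,2}(B,\M').$$
This map has Lipschitz trace, and $E(\hat u)\leq E(U)$ by \eqref{eq:lsc} and \eqref{eq:horizontal}.

Every ball $B'\subset B$ contains some $a_j$, so $f$ is essentially unbounded on $B'$ by \eqref{eq:horizontal}. The essential range of a Sobolev function on a ball is an interval. Hence the essential range of $e^{if}$ on $B'$ is all of $S^1$. The projection $\M'\to S^1$ is uniformly continuous, so the essential oscillation of $\hat u$ on $B'$ has a positive lower bound which is independent of $B'$.

It remains to construct a target in which $\hat u$ is minimizing. The composition of $\Pi$ with the projection $\M'\to\M$ is $1$-Lipschitz for the intrinsic distance of $\M'$. Since $\M'$ is a compact $C^1$ submanifold, the ratio of the intrinsic and the Euclidean distance is bounded and tends to $1$ at small scales. By Kirszbraun's theorem the composition extends to an $L$-Lipschitz map
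$$\hat\Pi=(\hat\Pi^0,\hat\Pi^1,\dots)\colon\R^m\to H$$
for some $L$. The compact set
$$F=\{y\in\M':\ \hat\Pi^j(y)\in\eps_jY\text{ for all }j\geq1\}$$
contains the essential image of $\hat u$, because $\hat\Pi\circ\hat u=U$.

Let $v\in W^{1,2}(B,\R^m)$ have the same trace as $\hat u$, and put $v^j=\hat\Pi^j\circ v$. Then $\sum_j|\nabla v^j|^2\leq L^2|\nabla v|^2$. Almost everywhere on $\{v\in F\}$ the partial derivatives can be computed along points of this set, so there we even have $\sum_j|\nabla v^j|^2\leq|\nabla v|^2$. The map $v^0$ has the trace of the linear map $u_0$, whence $E(u_0)\leq E(v^0)$. For $j\geq1$ we apply Lemma~\ref{lem:model} to $v^j/\eps_j$. Summation over $j$ gives
\begin{equation}\label{eq:penal}
E(\hat u)\leq E(U)\leq\int_{\{v\in F\}}|\nabla v|^2+C_2^2\int_{\{v\notin F\}}|\nabla v|^2,\qquad C_2^2=(1+C_1)L^2 .
\end{equation}

Finally, let $\{Q_i\}$ be a Whitney decomposition of $\R^m\setminus F$, with centers $c_i$. Choose smooth functions $\phi_i$ which equal $1$ near $Q_i$, are supported in slightly enlarged cubes, and satisfy $0\leq\phi_i\leq1$ and $|\nabla\phi_i|\leq C/\ell(Q_i)$. Divide the indices into finitely many classes $I_1,\dots,I_N$ so that the enlarged cubes within each class are disjoint. Define $Z=(Z_1,\dots,Z_N)$ by
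$$Z_l(y)=C_2\sum_{i\in I_l}\phi_i(y)\,(y-c_i).$$
Outside $F$ this map is smooth with bounded derivative, and $|Z|\leq C\dist(\cdot,F)$. So $Z$ is Lipschitz on $\R^m$ and vanishes on $F$. At every point outside $F$, one of the maps $Z_l$ has derivative $C_2\cdot\mathrm{id}$.

Let $X$ be the graph of $Z$ and let $u=(\hat u,0)$. Every map in $W^{1,2}(B,X)$ with the same trace as $u$ has the form $(v,Z\circ v)$ with $v$ as above. Its energy is at least the right hand side of \eqref{eq:penal}. Hence $u$ is minimizing, and we have seen that it satisfies (ii). Its values lie in the graph of $Z|_{\M'}$, which is a Lipschitz manifold homeomorphic to $S^8\times S^1$. This completes the proof. \qed

\end{document}
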